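\documentclass{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\bar{\mathbb{Q}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\hg}{\hat{\mathfrak{g}}}
\newcommand{\GL}{\mathrm{GL}}
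\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Iw}{\mathrm{Iw}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\supp}{supp}

\title{Monodromy and $L$-packets in rigid families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the irreducible constituents, at the places away from $p$, of the space of overconvergent eigenforms at \emph{every} point of the eigenvariety of a definite unitary, odd orthogonal or symplectic group. We make a Taylor--Wiles hypothesis, but impose no condition on the point or on the places. The answer depends only on the local Galois representation. It contains the whole $L$-packet of the Weil--Deligne representation, monodromy operator included, and every other constituent has more monodromy. Level raising and level lowering on these eigenvarieties follow. We use no form of Ihara's lemma.
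\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Emerton's theorem \cite{Em11} on the completed cohomology of modular curves describes the action of $\GL_2(\Q_\ell)$, for $\ell\neq p$, on a space of $p$-adic eigenforms. The answer sees the monodromy operator at $\ell$, and Emerton and Helm \cite{EH14} proposed its analogue for $\GL_n$. For the eigenvariety of a definite unitary group, Johansson, Newton and Sorensen \cite{JNS} proved the part of this picture which is visible to the Bernstein center: at a split place, all constituents of the space of eigenforms have the expected supercuspidal support. Their method interpolates traces, and as they point out it gives no information about monodromy. For example, it cannot decide whether an overconvergent eigensystem whose Galois representation is unramified at $v$ occurs in level prime to $v$. They also leave aside the non-split places, where a parameter corresponds to a whole $L$-packet.

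In this paper we determine the constituents at all points and all places away from $p$, and we do so for orthogonal and symplectic groups as well. We need some notation to state the result.

Let $F^+$ be a totally real field, and let $G_{/F^+}$ be a unitary, odd special orthogonal or symplectic group which is compact at infinity and split above $p$ (see \ref{groups}). Let $n\geq2$ be the dimension of the standard representation of its dual group, and assume $p>n$. The field $F$ is the relevant CM extension of $F^+$ in the unitary case, and $F=F^+$ otherwise. Let $\Sigma_0$ be any non-empty finite set of places away from $p$ which contains those where $G$ is ramified. We use tame levels $K^p=K_0K^\Sigma$, where $K^\Sigma$ is hyperspecial and $K_0\subset G_0=\prod_{v\in\Sigma_0}G(F_v^+)$. We fix an automorphic residual representation $\bar r$ and assume:
\begin{itemize}
\item[(TW)] $\zeta_p\notin F$, and $\bar r(\Gal_{F(\zeta_p)})$ is an enormous subgroup of $\GL_n$ (see \ref{galois}).
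\end{itemize}
A point $y=(x,\delta)$ of the eigenvariety $Y(K^p,\bar r)$ consists of a deformation $r_x$ of $\bar r$ and a character $\delta$ of the $p$-adic torus. As in \cite{JNS} we attach to it the admissible $G_0$-representation
$$
\Pi(y)=\varinjlim_{K_0}J_B^\delta\big(\hat S(K^p,E)_\m[\p_x]^{\mathrm{an}}\big).
$$

On the local side, let $\Pi_\phi$ be the $L$-packet of a parameter $\phi$, and let $I(\phi)$ be the sum of the standard modules of its members. Write $\phi\leq\phi'$ if the two parameters agree on the Weil group and the monodromy operator of $\phi$ is a degeneration of that of $\phi'$. We measure the monodromy by $|\phi|=\sum(a^3-a)$, where $a$ runs over the sizes of its Jordan blocks. A local Galois representation $\rho$ has a parameter $\phi_\rho$, and we put
$$
\PP(\rho)=\{\text{irreducible subquotients of the $I(\phi)$ with $\rho\preceq\phi$}\}.
$$
If Frobenius acts semisimply, $\rho\preceq\phi$ just means $\phi_\rho\leq\phi$. In general it is a slightly finer relation (Definition \ref{prec}), and $\rho\preceq\phi_\rho$ always holds.

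\begin{thm}\label{main}
Let $y=(x,\delta)$ be any point of $Y(K^p,\bar r)$, and let $\rho=(\rho_v)_{v\in\Sigma_0}$ be the collection of restrictions of $r_x$. Then $\Pi(y)$ has finite length, and its set of irreducible subquotients is $\PP(\rho)$. Moreover $[\Pi(y)]\geq[I(\phi)]$ in the Grothendieck group whenever $\rho\preceq\phi$. In particular:
\begin{itemize}
\item[(1)] Every member of the $L$-packet $\Pi_{\phi_\rho}$ occurs in $\Pi(y)$.
\item[(2)] If $\otimes_v\pi_v$ occurs, then for each $v$ either $\phi_{\pi_v}=\phi_{\rho_v}$, or these parameters agree on the Weil group and $|\phi_{\pi_v}|>|\phi_{\rho_v}|$.
\end{itemize}
\end{thm}

When $G_0$ is quasi-split the packet is non-empty, so $\Pi(y)$ determines $\phi_\rho$ together with its monodromy. If $G$ and $r_x$ are unramified at $v$, then $\Pi(y)$ contains a spherical vector at $v$.

At a split place of a unitary group, $\PP(\rho_v)$ is the set of constituents of a single standard module, as predicted by \cite{EH14}. At other places the constituents need not even have the same supercuspidal support. Suppose for instance that $G(F_v^+)$ is split $\SO_5$, and that $r_x$ is \emph{unramified} at $v$ with normalized Frobenius eigenvalues $\pm q_v^{\pm1/2}$. Then $\phi_{\rho_v}$ is a degeneration of the parameter of a unipotent supercuspidal representation, and that representation occurs in $\Pi(y)$.

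The geometric counterpart of Theorem \ref{main} is that one can raise and lower the level without leaving the point.

\begin{thm}\label{geom}
Let $y$ and $\rho$ be as above. Let $C$ be an irreducible component of the local deformation space at $\Sigma_0$ which contains $\rho$ and whose generic $L$-packet is non-empty. Then, for small enough $K_0$, some irreducible component of $Y(K^p,\bar r)$ passes through $y$ and maps into $C$.
\end{thm}

It is asked in \cite{JNS} whether $\Pi(y)$ is semisimple at generic points. This is so, even without a finite slope condition. Here a parameter is generic if it is maximal for $\leq$.

\begin{thm}\label{ss}
Suppose $G$ is unitary or orthogonal. If $r_x$ is a deformation of $\bar r$ with generic parameter at every $v\in\Sigma_0$, then $\varinjlim_{K_0}\hat S(K^p,E)_\m[\p_x]$ is a direct sum of members of the $L$-packet.
\end{thm}

These results do not determine $\Pi(y)$ up to isomorphism. We obtain only lower bounds for the multiplicities, and we do not show that the members of a packet occur equally often. We also say nothing about extensions at non-generic points. Finally, (TW) is stronger than the residual irreducibility assumed in \cite{JNS}.

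We now compare with earlier work. Level raising and lowering on the eigencurve were studied by Paulin \cite{Pau12} and Newton \cite{New11}, and Zhao \cite{Zha25} has a level raising theorem for $U(3)$. Bella\"iche and Chenevier \cite{BC09} at split places, and recently Mundy \cite{Mun26} for classical groups, bound the monodromy along a family by prescribing a type or a Hecke eigenvalue. Such bounds belong with the easier half of Theorem \ref{main}, which restricts what can occur. Our main point is the converse: everything the Galois representation allows does occur.

The strategy is as follows. The patched module in a classical weight lives on a union of components $C\times D$, with $C$ a component at $\Sigma_0$ and $D$ a crystalline component at $p$. If this support is a product, then so is the patched eigenvariety of \cite{BHS17}, and Theorem \ref{main} follows by semicontinuity. So we must show that whether $D$ is automorphic does not depend on $C$. This amounts to the following lifting theorem.

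\begin{thm}\label{lift}
Let $r$ and $r'$ be deformations of $\bar r$ which are crystalline above $p$ of the same weight, and lie on the same component of the crystalline deformation space. If $r$ is automorphic, then so is $r'$.
\end{thm}

The usual theorems either ask that $r$ and $r'$ also lie on the same components away from $p$, or restrict the component at $p$, cf. \cite{Tay08}, \cite{Tho12}, \cite{BLGGT}. After base change we may assume that the bad places are split and the ramification is unipotent. There are then two steps. First, the patched module is self-dual and has multiplicity one. If level raising failed, the function which cuts out the level raising divisor would therefore vanish to order two along it, which is absurd. So the set of automorphic $D$ can only grow with the monodromy on $C$. Second, Taylor's Ihara avoidance argument shows that the mod $p$ cycle of this set is independent of $C$. Hence the set cannot grow either, and this is level lowering.

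The use of self-duality to raise the level goes back to Clozel \cite{Clo00} and Bella\"iche--Graftieaux \cite{BGr06}, and the self-duality of patched modules was exploited by Manning \cite{Man21}. The formulation of Taylor's argument in terms of cycles rests on \cite{EG14} and \cite{Sho18}. The density argument for Theorem \ref{ss} is that of Emerton--Pa\v sk\=unas \cite{EP20}.

Sections \ref{notation} and \ref{ev} fix notation and recall what we need about the endoscopic classification and about eigenvarieties. Section \ref{local} is local, and identifies $\PP(\rho)$ with the set of limits of $L$-packets. We patch in section \ref{patching}. The two steps above are carried out in section \ref{unip}, and Theorem \ref{lift} is deduced in section \ref{comp}. The remaining theorems are proved in section \ref{pf}.

\section{Notation and terminology}\label{notation}

Our coefficient field is a finite extension $E/\Q_p$ with integers $\OO$, uniformizer $\varpi$ and residue field $k$. We enlarge it whenever convenient. Thus points are $\Qb$-points and irreducible components are geometrically irreducible. We fix $\Qb\simeq\mathbb C$. For a module or sheaf $M$ and a geometric point $z$, we write $M[z]$ for the \emph{dual} of the fiber at $z$.

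\subsection{Classical groups}\label{groups}

We allow three cases. In each we list the dual group $\hat G$, the group $\GG$ in which Galois representations take values, and their multiplier $\mu$. The cyclotomic character is $\epsilon$.
\begin{itemize}
\item[(U)] $G=U(V)$ for a positive definite hermitian space of dimension $n$ over a CM extension $F/F^+$. Here $\hat G=\GL_n$, $\GG=\GG_n$ is the group of \cite{CHT08}, and $\mu=\epsilon^{1-n}\delta_{F/F^+}^n$.
\item[(O)] $n$ is even and $G=\SO(V)$ for a positive definite quadratic space of dimension $n+1$. Here $\hat G=\Sp_n$, $\GG=\mathrm{GSp}_n$ and $\mu=\epsilon^{1-n}$.
\item[(S)] $n$ is odd and $G$ is a form of $\Sp_{n-1}$ which is compact at infinity and split at all finite places. Here $\hat G=\SO_n$, $\GG=\SO_n\times\GL_1\subset\GL_n$ and $\mu=\epsilon^{(1-n)/2}$.
\end{itemize}
Let $\hg=\mathrm{Lie}\,\hat G$ and $\Sigma=\Sigma_0\cup\{v|p\}$. The group $G_p=G(F^+\otimes\Q_p)$ is a product of split groups, with Borel subgroup $B$, torus $T$ and hyperspecial subgroup $K_p$. We always take $K_0=\prod_{v\in\Sigma_0}K_v$ with at least one torsion-free factor, so that all arithmetic stabilizers are trivial. Let $\HH=\HH(G_0,K_0)$ be the Hecke algebra.

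In case (U) let $\theta$ be the automorphism of $G$ given by complex conjugation in an orthogonal basis of $V$. In case (O) let $\theta=1$. In both cases $\pi\circ\theta\simeq\pi^\vee$ for every irreducible smooth representation $\pi$ of $G(F_v^+)$, by \cite[Ch.~4]{MVW} and the theorem of Gelfand--Kazhdan.

\subsection{$L$-packets}\label{packets}

Let $v\nmid p$, and let $\tilde v|v$ be a place of $F$. A Weil--Deligne representation is a pair $(\psi,N)$, where $\psi:W_{F_v^+}\rightarrow\GG$ is smooth with multiplier $\mu$ and $\psi^{-1}(\GG^\circ)=W_{F_{\tilde v}}$, and $N\in\hg$ satisfies $\Ad\,\psi(w)N=|w|N$. A \emph{parameter} is a $\hat G$-conjugacy class of Frobenius-semisimple pairs. Restricting to $W_{F_{\tilde v}}$ and twisting by $|\cdot|^{(n-1)/2}$ identifies these with the usual $L$-parameters of $G(F_v^+)$, viewed as $n$-dimensional representations as in \cite[Thm.~8.1]{GGP}.

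Write $\phi=\phi_0\oplus\bigoplus_i(\tau_i\oplus\tau_i^{c\vee})$ with $\phi_0$ discrete and the $\tau_i$ indecomposable. (At a split place in case (U), write $\phi=\bigoplus_i\tau_i$.) The scalars on the $\tau_i$ form a maximal torus $T_\phi$ of the centralizer of $\phi$. For $t\in T_\phi$ let $\phi_t$ be obtained by multiplying Frobenius by $t$. This twists each $\tau_i$ by an unramified character $\chi_{i,t}$. If $\St(\tau_i)$ is the essentially square-integrable representation with parameter $\tau_i$, we put
$$
I_t(\phi)=\bigoplus_{\sigma\in\Pi_{\phi_0}}\St(\tau_1)\chi_{1,t}\times\St(\tau_2)\chi_{2,t}\times\cdots\rtimes\sigma ,\qquad I(\phi)=I_1(\phi),
$$
which is zero if $\phi$ is not relevant for $G(F_v^+)$. This makes sense for $t\in T_\phi(A)$ with $A$ any $\Qb$-algebra, and the invariants under a compact open subgroup are finite free over $A$. Every parameter over an algebraically closed field $\Omega\supset\Qb$ is of the form $\phi_t$ with $t\in T_\phi(\Omega)$. It determines the inducing data up to association, so the semisimplification of $I_t(\phi)$ depends only on $\phi_t$.

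We use two properties of the local Langlands correspondence of \cite{Art13}, \cite{Mok15}, \cite{KMSW}, \cite{Ish24}.
\begin{itemize}
\item[(L1)] If $\phi$ is tempered, then $I(\phi)=\bigoplus_{\pi\in\Pi_\phi}\pi$. In general $[I(\phi)]$ is the sum of the classes of the standard modules of the members of $\Pi_\phi$.
\item[(L2)] The parameter of any subquotient of $I(\phi)$ agrees with $\phi$ on the Weil group, cf. \cite[Sect.~7]{DHKM}.
\end{itemize}
We apply the same notation to tuples indexed by $\Sigma_0$.

\subsection{Galois representations and deformations}\label{galois}

Let $\bar r:\Gal_{F^+}\rightarrow\GG(k)$ be automorphic of tame level $K^p$. Recall that an absolutely irreducible subgroup $\Gamma\subset\GL_n(k)$ is \emph{enormous} if it has no non-trivial $p$-group as a quotient, $H^0(\Gamma,\mathrm{ad}^0)=H^1(\Gamma,\mathrm{ad}^0)=0$, and every simple submodule of $\mathrm{ad}^0$ contains a nonzero vector fixed by an element of $\Gamma$ with $n$ distinct eigenvalues. This holds for instance if $\Gamma\supset\hat G^{\mathrm{der}}(\mathbb F_p)$ and $p$ is large compared to $n$. Hypothesis (TW) is in force throughout. The representation $\bar r$ is odd by \cite{BC11} and \cite{Tay12}.

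For $v\in\Sigma$ let $R_v$ be the maximal reduced $\OO$-flat quotient of the lifting ring of $\bar r|_{\Gal_{F_v^+}}$ with multiplier $\mu$. Put $R_0=\hat\otimes_{v\in\Sigma_0}R_v$ and $R_p=\hat\otimes_{v|p}R_v$, and let $X_0$ be the generic fiber of $R_0$. For a dominant algebraic character $\lambda$ of $T$, let $V_\lambda$ be the corresponding representation of $G_p$, and let $R_p^\lambda$ be the reduced flat quotient of $R_p$ classifying crystalline lifts of the matching Hodge type. By \cite[Sect.~3.3]{BG19}, each $R_v$ with $v\in\Sigma_0$ is equidimensional of relative dimension $\dim\hat G$, and the generic fiber of the lifting ring is already reduced. Moreover $R_p^\lambda[1/p]$ is regular of dimension $|\{v|p\}|\dim\hat G+[F^+:\Q]\dim\hat G/\hat B$.

Let $R_{\bar r}$ be the universal ring for deformations with multiplier $\mu$ which are unramified outside $\Sigma$ and of type $R_v$ at $v\in\Sigma$. A choice of universal lift makes it an $R_0\hat\otimes R_p$-algebra. A point $r$ of $R_{\bar r}$ is \emph{automorphic} if $r|_{\Gal_F}$ is attached to a regular algebraic (conjugate) self-dual cuspidal representation of $\GL_n(\A_F)$. That representation is tempered, and local-global compatibility holds for it at all finite places, by \cite{Car12} and \cite{Car14}.

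\subsection{Automorphic forms}\label{forms}

Let $\hat S(K^p,E)$ be the Banach space of continuous $E$-valued functions on $G(F^+)\backslash G(\A_{F^+,f})/K^p$. The ring $R_{\bar r}$ acts on its localization at the maximal ideal $\m$ attached to $\bar r$.

Since $\bar r|_{\Gal_F}$ is absolutely irreducible, an automorphic representation of $G$ which contributes to $\hat S(K^p,E)_\m$ has a cuspidal Arthur parameter. For such a parameter the multiplicity formula says that \emph{every member of the global $L$-packet occurs exactly once}. See \cite{KMSW}, \cite{Ish24} and \cite{Tai19} for the three cases; the results on which these depend have been completed in \cite{AGIKMS} and \cite{HD26}. An unramified packet has exactly one member with fixed vectors under a given hyperspecial subgroup. So if $r$ is automorphic and crystalline of weight $\lambda$, with parameter $\phi$ at $\Sigma_0$, then
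\begin{equation}\label{mult}
\Hom_{K_p}\big(V_\lambda,\hat S(K^p,E)_\m[\p_r]\big)\simeq\bigoplus_{\pi\in\Pi_\phi}\pi^{K_0}=I(\phi)^{K_0}.
\end{equation}
For all other points $r$ the left-hand side vanishes.

\section{Eigenvarieties}\label{ev}

Let $S=\OO[[y_1,\ldots,y_h]]$, let $R$ be a complete local Noetherian $S$-algebra with residue field $k$, and let $M$ be a compact $R$-module with a continuous $G_p$-action which is finite projective over $S[[K_p]]$. Let $\Pi=\Hom_\OO^{\mathrm{cts}}(M,E)$. By \cite[Sect.~3.1]{BHS17}, Emerton's Jacquet functor \cite{Em06} yields a coherent sheaf $\M$ on $(\Spf R)^{\mathrm{rig}}\times\hat T$ with
$$
\M[x,\delta]=J_B^\delta(\Pi[\p_x]^{\mathrm{an}}).
$$
Here $\hat T$ is the space of characters of $T$. We let $\WW$ be the space of characters of $T\cap K_p$. For $h=0$, $R=R_{\bar r}$ and $\Pi=\hat S(K^p,E)_\m$, the support of $\M$ is the eigenvariety $Y(K^p,\bar r)$, and $\M[y]=\Pi(y)^{K_0}$.

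Put $M(\lambda)=M\otimes_{\OO[[K_p]]}V_\lambda^\circ$ for a $K_p$-stable lattice $V_\lambda^\circ$. This is finite free over $S$, and the spherical Hecke algebra $\HH_p$ of $G_p$ acts on $M(\lambda)[1/p]$. Call $\delta\in\hat T$ \emph{very classical} of weight $\lambda$ if $\delta=\lambda\delta_{\mathrm{sm}}$ has non-critical slope, $\delta_{\mathrm{sm}}$ is unramified, and $\Ind_{\bar B}^{G_p}(\delta_{\mathrm{sm}}\delta_B^{-1})$ is irreducible. Let $s_\delta$ be the character of $\HH_p$ attached to this principal series.

\begin{lem}\label{dense}
The support of $\M$ is equidimensional of dimension $h+\dim\WW$, and its points with very classical $\delta$ are Zariski dense. For very classical $\delta$ of weight $\lambda$ and any $x$, the space $\M[x,\delta]$ is the $s_\delta$-eigenspace of $M(\lambda)[x]$.
\end{lem}

\begin{proof}
The first sentence is proved in \cite[Sect.~3.3]{BHS17}, by an argument which uses only projectivity and \cite[Prop.~4.2.36]{Em06}. Namely, the support is covered by affinoids whose components are finite and surjective over affinoid opens in $(\Spf S)^{\mathrm{rig}}\times\WW$, and each irreducible component has Zariski open image there. So each component contains a point of algebraic weight. The slopes are constant near that point, so every nearby point of sufficiently regular dominant weight is very classical.

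For the second sentence, \cite[Thm.~4.4.5]{Em06} and second adjointness identify $\M[x,\delta]$ with $\Hom_{G_p}(V_\lambda\otimes\Ind_{\bar B}^{G_p}(\delta_{\mathrm{sm}}\delta_B^{-1}),\Pi[\p_x])$. Being irreducible, the principal series is the universal representation generated by a spherical vector with eigenvalues $s_\delta$.
\end{proof}

\section{Interpolation of $L$-packets}\label{local}

Everything in this section is a product over $v\in\Sigma_0$, and we suppress $v$. Let $\rho$ be a point of $X_0$. Its Weil--Deligne representation can be written as $(\psi\cdot e^{\xi\deg},N)$. Here $\phi_\rho=(\psi,N)$ is Frobenius-semisimple, $\deg$ is the unramified homomorphism sending a Frobenius element $\Phi$ to $1$, and $\xi$ is nilpotent and commutes with $\psi$ and $N$. Let $H\subset\hat G$ be the centralizer of $\psi$, with Lie algebra $\mathfrak h$, and let $V_\psi\subset\hg$ be the space of all monodromy operators for $\psi$. The parameters which agree with $\phi_\rho$ on the Weil group correspond to the finitely many $H$-orbits in $V_\psi$, and $\leq$ is the closure order. The generic parameter is the open orbit. Tempered parameters are generic.

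Consider the scheme
$$
\CC=\{(\xi',N')\in\mathfrak h\times V_\psi:[\xi',N']=0\}.
$$
Over the orbit of a parameter $\phi$ it is a vector bundle of total dimension $\dim H$. Let $\CC_\phi$ be the closure of this bundle. The $\CC_\phi$ partition the set of irreducible components of $\CC$.

\begin{defn}\label{prec}
We write $\rho\preceq\phi$ if $(\xi,N)\in\CC_\phi$. The set $\PP(\rho)$ consists of the irreducible subquotients of the $I(\phi)$ with $\rho\preceq\phi$.
\end{defn}

Clearly $\rho\preceq\phi_\rho$. Also $\rho\preceq\phi$ implies $\phi_\rho\leq\phi$, and the converse holds if $\xi=0$.

\begin{lem}\label{size}
If $\pi\in\PP(\rho)$, then $\phi_\pi=\phi_\rho$ or $|\phi_\pi|>|\phi_\rho|$. If $\phi$ is generic, then $[I(\phi)]=\sum_{\pi\in\Pi_\phi}[\pi]$.
\end{lem}

\begin{proof}
The ranks of the powers of $N$ on the isotypic components of $\psi$ are semicontinuous and determine the parameter. So $\phi<\phi'$ implies that the Jordan types are strictly ordered, and hence that $|\phi|<|\phi'|$.

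Next, the sum of the squares of the real exponents of the Frobenius eigenvalues is $\|\nu\|^2+|\phi|/12$, where $\nu$ is the Langlands exponent of $\phi$. A constituent of a standard module other than its Langlands quotient has strictly smaller $\|\nu\|$, by \cite[XI.2.13]{BW}. By (L2) it therefore has strictly larger $|\phi|$. Both claims now follow from (L1).
\end{proof}

The next lemma uses a well-known local model for the space of parameters.

\begin{lem}\label{model}
The completed local ring $\hat R$ of $\hat G\times\CC$ at $(1,\xi,N)$ is a power series ring over $\hat\OO_{X_0,\rho}$. Let $\fb\subset\hat R$ be a minimal prime which belongs to $\CC_\phi$. Then there are a local domain $A_\fb$, finite over and containing $\hat R/\fb$, and an element $t\in T_\phi(A_\fb)$ which reduces to $1$, such that the parameter at the geometric generic point of $A_\fb$ is $\phi_t$.
\end{lem}

We call $\fb$ a \emph{branch} of $X_0$ at $\rho$ and write $\phi=\phi_\fb$. The $\phi_\fb$ are exactly the parameters with $\rho\preceq\phi$. If $\phi_\rho$ is generic, then $X_0$ is smooth at $\rho$ and its only branch has parameter $\phi_\rho$.

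\begin{proof}
The ring $\hat\OO_{X_0,\rho}$ pro-represents the lifts of the Weil--Deligne representation of $\rho$ to Artinian $\Qb$-algebras, cf. \cite{BG19}. To $(g,\xi',N')$ we attach the conjugate of $(\psi e^{\xi'\deg},N')$ by $g$, and we must show that this map is formally smooth.

First ignore the monodromy. Inertia has finite image, so every lift is conjugate to one which is constant on inertia. Let $\hat G^I$ be the centralizer of inertia. For such a lift the image of $\Phi$ is an arbitrary point of $\psi(\Phi)\hat G^I$ lifting $\psi(\Phi)e^\xi$. The map $\hat G^I\times H\rightarrow\psi(\Phi)\hat G^I$ given by $(g,u)\mapsto g\psi(\Phi)ug^{-1}$ is smooth at $(1,e^\xi)$, because $1-\Ad(\psi(\Phi)e^\xi)$ is invertible on $\hg^I/\mathfrak h$. It remains to note that $N'$ is a monodromy operator for $\psi e^{\xi'\deg}$ if and only if $N'\in V_\psi$ and $[\xi',N']=0$. To see this, decompose $N'$ under $\Ad\,\psi(\Phi)$ and use that $\mathrm{ad}\,\xi'$ is nilpotent.

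Now let $A_\fb$ be obtained by adjoining the eigenvalues of $e^{\xi'}$, all of which reduce to $1$. Over an algebraic closure of its fraction field we may conjugate $N'$ by $H$ to the monodromy operator of $\phi$. The eigenvalues generate a torsion-free group. So the semisimple part of $e^{\xi'}$ lies in a torus centralizing $\phi$, and is conjugate to an element $t$ of $T_\phi$. The coordinates of $t$ are among these eigenvalues.
\end{proof}

Let $C$ be an irreducible component of $X_0$, and let $\phi_t$ be the parameter at its geometric generic point. We let $I_C$ be the semisimplification of $I_t(\phi)^{K_0}$. Its trace is Galois invariant, so it takes values in the function field of $C$ over $\Qb$. Put $\bar R_0=R_0\otimes_\OO\Qb$ and
$$
J=\{j\in\bar R_0\otimes\HH:\ \mathrm{tr}(jf\,|\,I_C)=0\text{ for all $f\in\HH$ and all $C$}\}.
$$
This is the common annihilator of the $I_C$. Let $\mathcal A_\rho$ be the fiber of $(\bar R_0\otimes\HH)/J$ at $\rho$.

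\begin{prop}\label{ideal}
The algebra $\mathcal A_\rho$ is finite-dimensional. Its simple modules are the nonzero $\pi^{K_0}$ with $\pi\in\PP(\rho)$.
\end{prop}

\begin{proof}
Finitely many $f$ suffice in the definition of $J$, so its formation commutes with the flat base change to the reduced ring $\hat R$. Thus $\hat J=J\otimes\hat R$ is the radical of the trace forms of the modules $L_\fb=I_t(\phi_\fb)^{K_0}$ over $A_\fb$ given by Lemma \ref{model}. If $J'$ is the annihilator of $L=\bigoplus_\fb L_\fb$, then $J'\subset\hat J$ and $\hat J/J'$ is nilpotent. The module $L$ is finite over $\hat R$. So $(\hat R\otimes\HH)/J'$ is a finite $\hat R$-algebra, and its simple modules are the simple subquotients of $L$. These are the constituents of the special fibers $I(\phi_\fb)^{K_0}$.
\end{proof}

\begin{cor}\label{upper}
The ideal $J$ annihilates $\hat S(K^p,E)_\m$. Hence all irreducible subquotients of $\varinjlim_{K_0}\hat S(K^p,E)_\m[\p_x]$ lie in $\PP(\rho)$, where $\rho$ is the restriction of $r_x$.
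\end{cor}

\begin{proof}
The smooth vectors are dense. By \ref{forms} they form a direct sum of modules $\pi^{K_0}$ on which $R_0$ acts through a point $\rho'$ with $\pi\in\Pi_{\phi_{\rho'}}\subset\PP(\rho')$. Now apply Proposition \ref{ideal} to $\rho'$ and then to $\rho$.
\end{proof}

\section{Patching}\label{patching}

\begin{prop}\label{patch}
There are rings $S_\infty=\OO[[y_1,\ldots,y_h]]$ and $R_\infty=R_0\hat\otimes R_p[[x_1,\ldots,x_g]]$, a map $S_\infty\rightarrow R_\infty$, and an $R_\infty$-module $M_\infty$ with commuting actions of $G_p$ and $\HH$, with the following properties. We write $\fa=(y_1,\ldots,y_h)$.
\begin{itemize}
\item[(1)] $M_\infty$ is finite projective over $S_\infty[[K_p]]$. It is projective over $S_\infty[[K_p\times K_0'/K_0]]$ if $K_0$ is normal in a level $K_0'$ which still has a torsion-free factor.
\item[(2)] There is a surjection $R_\infty/\fa\rightarrow R_{\bar r}$ of $R_0\hat\otimes R_p$-algebras, and a compatible identification of $M_\infty/\fa$ with the dual of $\hat S(K^p,\OO)_\m$.
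\item[(3)] $R_\infty$ acts on $M_\infty(\lambda)$ through $R_\infty^\lambda=R_\infty\otimes_{R_p}R_p^\lambda$, and $\dim R_\infty^\lambda=\dim S_\infty$. The algebra $\HH_p$ acts on $M_\infty(\lambda)[1/p]$ through a map $\HH_p\rightarrow R_p^\lambda[1/p]$.
\item[(4)] $J$ annihilates $M_\infty\otimes\Qb$.
\item[(5)] In cases (U) and (O), if $K_0$ is $\theta$-stable, there is an $R_\infty$-linear isomorphism
$$
M_\infty(\lambda)[1/p]\simeq\Hom_{S_\infty}(M_\infty(\lambda),S_\infty)[1/p]
$$
which is equivariant for the anti-involution of $\HH$ induced by $\gamma\mapsto\theta(\gamma)^{-1}$.
\end{itemize}
\end{prop}

\begin{proof}
This is the construction of \cite[Sect.~2]{CEG}, cf. \cite[Thm.~3.5]{BHS17}. We recall its input, to make clear that it applies here, and then check the last three properties.

By (TW) there is an integer $q$, and for each $m\geq1$ a set $Q_m$ of $q$ places $w\notin\Sigma$ where $G$ is split, such that $q_w\equiv1$ mod $p^m$, the matrix $\bar r(\mathrm{Frob}_w)$ has $n$ distinct eigenvalues, and $H^1(\Gal_{F^+,\Sigma},\hg(1))$ injects into $\bigoplus_{w\in Q_m}H^1(F_w^+,\hg(1))$. See \cite[Prop.~2.5.9]{CHT08}, and \cite{Whi22}, \cite{PW26} for connected $\GG$. We frame at all places of $\Sigma$, so the nature of these places plays no role. By the Greenberg--Wiles formula and oddness, the framed deformation ring with ramification allowed at $Q_m$ is generated over $R_0\hat\otimes R_p$ by $g=q\,\mathrm{rk}\,\hat G-[F^+:\Q]\dim\hat G/\hat B$ elements.

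At $w\in Q_m$ we use the subgroup $\Iw_1\subset\Iw$ whose quotient $\Delta_w$ is the $p$-part of the finite torus. We localize at a maximal ideal of the algebra of $U$-operators, given by an ordering of the Frobenius eigenvalues. The dual of the resulting space of $p$-adic forms is projective over $\OO[[\prod_w\Delta_w\times K_p\times K_0'/K_0]]$, since the stabilizers are trivial. The groups $\Delta_w$ act through the deformation ring, and the coinvariants recover the original level, cf. \cite[Sect.~7]{BHKT} and \cite{Whi22}. We add the framing variables and patch along an ultrafilter as in \cite[Sect.~9]{Sch18}. This gives (1) and (2), with $h=q\,\mathrm{rk}\,\hat G+|\Sigma|\dim\hat G$, and the equality of dimensions in (3).

Patching is functorial, so an integral relation which holds for all $m$ holds in the limit. Local-global compatibility above $p$ then gives (3), because $\HH_p$ is generated by the coefficients of the characteristic polynomials of the Satake parameters and their inverses, and these come from crystalline Frobenius. The proof of Corollary \ref{upper} gives (4).

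For (5), choose an adelic point $a$, trivial at $\Sigma_0$, such that $\theta'=\Ad(a^{-1})\circ\theta$ preserves $K_pK^\Sigma$ and is a Chevalley involution above $p$ and at $Q_m$. Fix a nondegenerate contravariant form $(\ ,\ )$ on the coefficient lattice. On classical forms of weight $\lambda$ consider
$$
\langle f,f'\rangle=\sum_{\gamma}\big(f(\gamma),f'(\theta(\gamma)a)\big),
$$
where $\gamma$ runs over the double cosets for the intersection of the level with its image under $\theta'$. Translation by $\gamma$ has adjoint $\theta'(\gamma)^{-1}$, so the spherical Hecke operators are self-adjoint.

At $w\in Q_m$ write $\Iw_1=\bar N_1T_1N_0$, and define the $U$-operators using the $t$ with $tN_0t^{-1}\supset N_0$. Up to a power of $q_w$ we have $U_tf=e_{\bar N_1}tf$, where $e$ denotes averaging. The adjoint of $e_{\bar N_1}$ is $e_{N_1}$, which fixes $f'$. So $\langle e_{\bar N_1}tf,f'\rangle=\langle tf,f'\rangle=\langle f,tf'\rangle=\langle f,e_{\bar N_1}tf'\rangle$. Thus the $U$-operators and diamond operators are self-adjoint. Averaging from $\Iw_1$-invariants to $\theta'(\Iw_1)$-invariants is bijective, since the Hecke operator of the long Weyl element is invertible over $\mathbb Z[1/q_w]$. Therefore the pairing is perfect up to a power of $p$ which depends only on $\lambda$, and it remains so after localization. It corresponds to an $\OO[\prod_w\Delta_w]$-bilinear pairing with values in the group ring. We patch these pairings to obtain (5).
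\end{proof}

Fix $\lambda$ and write $M=M_\infty(\lambda)[1/p]$. The irreducible components of $\Spec R_\infty^\lambda[1/p]$ are the products $C\times D$, where $C$ is a component of $X_0$ and $D$ is a component of the regular scheme $\Spec R_p^\lambda[[x_1,\ldots,x_g]][1/p]$. By (1) and (3) the module $M$ is maximal Cohen--Macaulay over the reduced ring $R_\infty^\lambda[1/p]$. So its support is a union of components, and its annihilator is a radical ideal.

\begin{lem}\label{fibers}
Suppose $C\times D\subset\supp M$, and let $z=(\rho,d)$ be a point of $C\times D$.
\begin{itemize}
\item[(1)] $C\times D$ contains an automorphic point. At its geometric generic point $\eta$, the semisimplification of $M[\eta]$ is $I_C$.
\item[(2)] For every branch $\fb$ of $C$ at $\rho$ we have $[M[z]]\geq[I(\phi_\fb)^{K_0}]$.
\item[(3)] If $\supp M$ is regular at $z$, then $M$ is free over it near $z$ and equality holds in (2). If moreover Proposition \ref{patch}(5) applies and $I(\phi_\fb)$ is multiplicity free, then $M[z]$ is semisimple.
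\end{itemize}
\end{lem}

\begin{proof}
Freeness in (3) is the Auslander--Buchsbaum formula. Given $z$ and $\fb$, choose a valuation ring $W$ with algebraically closed fraction field which dominates the domain $A_\fb\hat\otimes\hat\OO_{D,d}$. Its generic point lies over $\eta$. By Brauer--Nesbitt, an $\HH$-module with a stable $W$-lattice has a well-defined specialization in the Grothendieck group. That of $I_C$ is $[I(\phi_\fb)^{K_0}]$, by Lemma \ref{model}. The torsion-free quotient of $M\otimes W$ is a lattice whose reduction is a quotient of the fiber at $z$. So the specialization of $M[\eta]$ is at most $[M[z]]$, with equality if $M$ is free near $z$. Hence (1) implies (2) and the equality in (3).

To prove (1), note that $C\times D$ is finite over $\Spec S_\infty[1/p]$ and has the same dimension. So it contains a point $z_0$ above $\fa$, which is automorphic. Its parameter $\phi$ is tempered, so $z_0$ is a regular point. By (\ref{mult}) and the previous paragraph, $M[\eta]$ and $I_C$ have the same specialization $[I(\phi)^{K_0}]$ at $z_0$. This is multiplicity free by (L1). So $I_C$ is multiplicity free, and its constituents have disjoint nonzero specializations. Every constituent of $M[\eta]$ is a constituent of $I_C$, by Proposition \ref{patch}(4). It follows that each of them occurs exactly once.

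Finally let $R$ be the coordinate ring of $\supp M$. The module $\Hom_{S_\infty[1/p]}(R,S_\infty[1/p])$ is free of rank one near a regular point. So Proposition \ref{patch}(5) shows that $M[z]$ is isomorphic to its $\theta$-twisted dual. The same holds for every simple $\HH$-module by \ref{groups}. Each simple submodule of $M[z]$ is therefore also a quotient. If it has multiplicity one, it splits off.
\end{proof}

\section{The case of unipotent ramification at split places}\label{unip}

In this section we are in case (U), and $\Sigma_0=\Sigma_1\sqcup\{v_0\}$ consists of split places. For $v\in\Sigma_1$ we assume that $q_v\equiv1$ mod $p$ and that $\bar r|_{\Gal_{F_{\tilde v}}}$ is trivial. We take $V$ to be the standard hermitian space, so that $\theta$ is inverse transpose at split places. Let $K_v$ be the first principal congruence subgroup for $v\in\Sigma_1$, and a torsion-free principal congruence subgroup for $v=v_0$.

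We regroup the factors of $R_\infty^\lambda$. Now $C$ denotes a component at $\Sigma_1$, and $D$ is a component of all the remaining factors, including the one at $v_0$. Call $C$ \emph{unipotent} if inertia acts unipotently on it. Put
$$
\DD(C)=\{D:\ C\times D\subset\supp M\}.
$$

\begin{prop}\label{indep}
The set $\DD(C)$ is the same for all unipotent components $C$.
\end{prop}

A unipotent parameter is given by a collection of segments, that is, sequences of Frobenius eigenvalues with consecutive ratios $q_v$.

\begin{lem}\label{node}
Let $v\in\Sigma_1$, and let $C_v'$ be a unipotent component at $v$ whose generic monodromy is nonzero. Then $C_v'$ contains a point $\rho_v$ with the following properties.
\begin{itemize}
\item[(1)] Frobenius has $n$ distinct eigenvalues. Exactly two of the segments, $\Delta$ and $\Delta'$, are linked: $\Delta$ ends in $\alpha$, $\Delta'$ begins with $\beta$, and $\alpha/\beta=q_v$.
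\item[(2)] Exactly one other component $C_v$ contains $\rho_v$. It is unipotent, and its generic monodromy has smaller rank.
\item[(3)] $C_v$ is regular at $\rho_v$, its branch there has parameter $\phi_{\rho_v}$, and $\alpha/\beta-q_v$ is part of a regular system of parameters of its completed local ring.
\end{itemize}
\end{lem}

\begin{proof}
Let $\rho'$ be a general point of $C_v'$. It lies on no other component. Since $\CC_\phi$ contains $\mathrm{Lie}\,T_\phi\times\{N\}$, we may assume that eigenvalues in different segments have no ratio in $\{1,q_v^{\pm1}\}$. Choose a nonzero proper subrepresentation of an indecomposable summand of $\rho'$. After conjugating by $\GL_n(\OO)$ it is spanned by the first basis vectors. Multiplying the off-diagonal block by $t$ gives a family of lifts over $\OO\langle t\rangle$. Both operations preserve the trivial residual representation and move $\rho'$ in an irreducible family, so they stay inside $C_v'$. The point $\rho_v$ at $t=0$ satisfies (1).

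At $\rho_v$ the group $H$ is the diagonal torus, and $V_\psi$ has one coordinate $y_e$ for each pair $e$ of eigenvalues with ratio $q_v$. The scheme $\CC$ is defined by the equations $x_ey_e=0$, where the $x_e$ are the corresponding linearly independent roots. All $y_e$ are nonzero at $\rho_v$ except for $e=(\alpha,\beta)$. So there are two smooth branches, $x_e=0$ and $y_e=0$ for this $e$. Comparing ranks, the first belongs to $C_v'$ and the second to a different component $C_v$. On the second, $\alpha/\beta-q_v$ is a unit times $x_e$.
\end{proof}

Call two unipotent components $C$ and $C'$ \emph{adjacent} if they agree away from one place $v$, and are related at $v$ as in the lemma.

\begin{lem}\label{raise}
If $C$ and $C'$ are adjacent, then $\DD(C)\subset\DD(C')$.
\end{lem}

\begin{proof}
Suppose $D\in\DD(C)\setminus\DD(C')$. Let $z\in C\times D$ have coordinate $\rho_v$ at $v$, and general coordinates elsewhere. Then $C\times D$ and $C'\times D$ are the only components through $z$, so $\supp M$ is regular at $z$. At the places other than $v$ the representation $I(\phi)$ attached to $z$ is irreducible. At $v$ it is a subquotient of a regular principal series, and so is multiplicity free. By Lemma \ref{fibers}(3), $M[z]$ is semisimple.

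Let $(A,\m_A)$ be the completed local ring of $C\times D$ at $z$. Let $L$ be the submodule of $\Hom_A(M\otimes A,A)$ fixed by the Iwahori subgroup at $v$. It is a nonzero free $A$-module with an action of the Iwahori--Hecke algebra. Let $\vartheta_1,\ldots,\vartheta_n$ be the Bernstein generators of this algebra. The module $I_C$ is irreducible, so by Lemma \ref{fibers}(1) the generic fiber of $L$ is a sum of copies of the Iwahori invariants of a product of twisted Steinberg representations. By the geometric lemma, the weights of $(\vartheta_i)$ on it are the shuffles of the segments, whose entries are the Frobenius eigenvalues in $A$. These weights are distinct modulo $\m_A$. Hence $L=\bigoplus_wL_w$, where $w$ runs over the shuffles, each $L_w$ is nonzero, and $\vartheta_i$ acts on $L_w$ by the scalar $w_i$.

Let $w$ be a concatenation of the segments which begins with $\Delta,\Delta'$. Then $(w_i,w_{i+1})=(\alpha,\beta)$ for some $i$. Exchanging these two entries gives another shuffle $w'$. The intertwining element $\mathcal I=T_i(1-\vartheta_{i+1}/\vartheta_i)-(q_v-1)$ maps $L_w$ to $L_{w'}$ and $L_{w'}$ to $L_w$, and the Bernstein relations give
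$$
\mathcal I^2=(q_v-\vartheta_i/\vartheta_{i+1})(q_v-\vartheta_{i+1}/\vartheta_i).
$$
On $L_w$ this is a unit times $\alpha/\beta-q_v$.

At the point $z$, the generic constituent is obtained by joining $\Delta$ and $\Delta'$ into one segment. So $w$ is one of its weights and $w'$ is not. Since $L/\m_AL$ is semisimple, $L_w/\m_AL_w$ and $L_{w'}/\m_AL_{w'}$ lie in complementary submodules. Therefore \emph{both} maps $\mathcal I$ vanish modulo $\m_A$. This gives $\alpha/\beta-q_v\in\m_A^2$, which contradicts Lemma \ref{node}(3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{indep}]
For $v\in\Sigma_1$ choose $n$ distinct characters of $k_v^\times$ of order dividing $p$. Together they define a character $\chi$ of $\Iw=\prod_{v\in\Sigma_1}\Iw_v$. Let $M_\chi$ and $M_1$ be the coinvariants of $M_\infty(\lambda)$ for $\chi$ and for the trivial character. By Proposition \ref{patch}(1) they are finite free over $S_\infty$, and clearly $M_\chi/\varpi\simeq M_1/\varpi$.

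We compare cycles, identifying a component with its closure in the integral deformation space. A bar denotes reduction modulo $\varpi$. This operation commutes with products and with taking the cycle of an $\OO$-flat module \cite[Sect.~2.2]{EG14}. For unipotent $C$ let $d_C>0$ be the dimension of the $\Iw$-invariants of $I_C$. We need two known facts.
\begin{itemize}
\item By \cite[Prop.~3.1]{Tay08} there is exactly one component $C_\chi$ with inertial type $\chi$, and the special fibers of distinct unipotent components have no irreducible component in common.
\item By \cite[Thm.~4.6]{Sho18}, the map which sends a representation $\sigma$ of $\GL_n(\OO_{F_{\tilde v}})$ to the sum of the components, each weighted by the multiplicity of $\sigma$ in its generic representation, is compatible with reduction modulo $\varpi$. Applied to the inductions of $\chi$ and $1$, this gives $\overline{[C_\chi]}=\sum_Cd_C\overline{[C]}$, with $C$ running over the unipotent components.
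\end{itemize}

Let $m_D$ be the dimension of the $K_{v_0}$-invariants of the generic representation on the factor of $D$ at $v_0$, and put $\ZZ(C)=\sum_{D\in\DD(C)}m_D[D]$. By Lemma \ref{fibers}(1) all these coefficients are positive, the cycle of $M_1$ is $\sum_Cd_C[C]\times\ZZ(C)$, and the cycle of $M_\chi$ is $[C_\chi]\times\ZZ(C_\chi)$. Reducing modulo $\varpi$ we find
$$
\sum_Cd_C\,\overline{[C]}\times\big(\overline{\ZZ(C)}-\overline{\ZZ(C_\chi)}\big)=0.
$$
The cycles $\overline{[C]}$ are nonzero and have no common components. So $\overline{\ZZ(C)}$ is independent of $C$.

Now let $C$ and $C'$ be adjacent. By Lemma \ref{raise} the cycle $\ZZ(C')-\ZZ(C)$ is effective. Its reduction is zero, so it is zero, and $\DD(C)=\DD(C')$. By Lemma \ref{node}, every unipotent component is joined by a chain of adjacencies to the unique unramified component.
\end{proof}

\section{Automorphic components}\label{comp}

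We return to a general $G$ and $\Sigma_0$. The following contains Theorem \ref{lift}.

\begin{thm}\label{finite}
Let $D$ be a component of $R_p^\lambda$ which contains the restriction of an automorphic point $r$ of $R_{\bar r}$. Let $R_{\bar r}^D$ be the quotient of $R_{\bar r}$ on which the restriction above $p$ lies in $D$. Then $R_{\bar r}^D$ is finite over $\OO$, and all its points are automorphic.
\end{thm}

\begin{proof}
Only finitely many inertial types occur on $X_0$. So we can choose a solvable imaginary CM extension $F'/F$ such that:
\begin{itemize}
\item $F'$ is linearly disjoint from the extension of $F$ cut out by $\bar r$ and $\zeta_p$;
\item $F'/F'^+$ is unramified at all finite places and split above $\Sigma$;
\item at each place above $\Sigma_0$, the residue field has order $\equiv1$ mod $p$, the representation $\bar r$ is trivial, and all points of $X_0$ become unipotently ramified.
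\end{itemize}
In all three cases, the restrictions of our deformations to $\Gal_{F'}$ extend to $\GG_n$-valued representations of $\Gal_{F'^+}$ as in case (U), cf. \cite[Sect.~1.1]{BLGGT}, and (TW) still holds. Let $G'$ be the unitary group of the standard hermitian space over $F'$. It is unramified at all finite places. Let $\Sigma_1$ be the set of places above $\Sigma_0$, and let $v_0\nmid p$ be any further split place. We are then in the situation of section \ref{unip}.

Restriction maps $D$ into a single crystalline component over $F'$, as the latter are disjoint in the generic fiber. Let $D'$ be the product of that component with the unramified component at $v_0$ and the patching variables. By solvable base change and (\ref{mult}), the point $r|_{\Gal_{F'}}$ lies in the support of the patched module $M_\infty'(\lambda)$ for $G'$. It lies on a unique component, so $D'\in\DD(C)$ for one unipotent $C$. By Proposition \ref{indep} this holds for all of them.

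Let $R'$ be the global deformation ring over $F'$ defined by $D'$ and by the union of the unipotent components. We have shown that
$$
\Spec R'\subset\supp M_\infty'(\lambda)\cap V(\fa)=\supp\big(M_\infty'(\lambda)/\fa\big).
$$
The last module is finite over $\OO$. So $R'$ is finite over $\OO$, and its points are automorphic. The restriction map $R'\rightarrow R_{\bar r}^D$ is finite, as in \cite[Lem.~1.2.3]{BLGGT}. Indeed, modulo the maximal ideal of $R'$ the universal deformation has finite image, and $R_{\bar r}^D$ is topologically generated by traces. Finally, automorphy of an irreducible representation descends along $F'/F$ by \cite[Lem.~2.2.2]{BLGGT}.
\end{proof}

In the notation of section \ref{patching}, call $D$ \emph{automorphic} if $C\times D\subset\supp M$ for some $C$.

\begin{cor}\label{product}
We have $C\times D\subset\supp M$ if and only if $D$ is automorphic and $I_C\neq0$. Consequently, if $d$ lies on an automorphic component and $\rho$ is any point of $X_0$, then
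$$
[M[\rho,d]]\geq[I(\phi)^{K_0}]\qquad\text{whenever }\rho\preceq\phi.
$$
\end{cor}

\begin{proof}
The conditions are necessary by Lemma \ref{fibers}(1). For the converse we follow Khare and Wintenberger. The quotient of $R_{\bar r}^D$ defined by $C$ has Krull dimension at least one by \cite[Prop.~4.2.6]{BG19}, because $\bar r$ is odd, the weight is regular, and $H^0(F^+,\hg(1))=0$. It is finite over $\OO$ by Lemma \ref{fibers}(1) and Theorem \ref{finite}. So it has a point $r'$ in characteristic zero, and $r'$ is automorphic. Its parameter $\phi'$ is tempered, so $C\times D$ is the only component through it, and $\dim I(\phi')^{K_0}=\dim I_C>0$ by Lemma \ref{model}. By (\ref{mult}) the point $r'$ lies in $\supp M$. Hence so does $C\times D$.

For the inequality, write $\phi=\phi_\fb$ for a branch $\fb$ of a component $C$. If $I_C=0$ then $I(\phi)^{K_0}=0$. Otherwise we apply Lemma \ref{fibers}(2).
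\end{proof}

\section{Proof of the main result}\label{pf}

We apply section \ref{ev} to $M_\infty$. This gives a coherent sheaf $\M_\infty$ on the rigid space $X_0\times Z$, where $Z=(\Spf R_p[[x_1,\ldots,x_g]])^{\mathrm{rig}}\times\hat T$. By Proposition \ref{patch}(2), the locus $\fa=0$ in its support is $Y(K^p,\bar r)$, and $\M_\infty[y]=\Pi(y)^{K_0}$ there.

Let $Z_{\mathrm{cl}}\subset Z$ be the set of pairs $(d,\delta)$ such that $\delta$ is very classical of some weight $\lambda$, the point $d$ lies on an automorphic component of weight $\lambda$, and the map $\HH_p\rightarrow R_p^\lambda[1/p]$ specializes at $d$ to $s_\delta$. Let $Y_p$ be the Zariski closure of $Z_{\mathrm{cl}}$. Let $X_0(K_0)$ be the union of the components $C$ with $I_C\neq0$.

\begin{prop}\label{fam}
The support of $\M_\infty$ is $X_0(K_0)\times Y_p$. For all $\rho\in X_0$ and $u\in Y_p$,
$$
[\M_\infty[\rho,u]]\geq[I(\phi)^{K_0}]\qquad\text{whenever }\rho\preceq\phi.
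$$
\end{prop}

\begin{proof}
By Lemma \ref{dense} and Corollary \ref{product}, the very classical points of the support lie in $X_0(K_0)\times Z_{\mathrm{cl}}$. They are Zariski dense, which gives one inclusion. The other inclusion follows from the inequality.

Fix $\rho$ and $\phi$. If $u=(d,\delta)\in Z_{\mathrm{cl}}$, then $\M_\infty[\rho,u]=M[\rho,d]$ by Lemma \ref{dense}, and the inequality is Corollary \ref{product}. Now the finite-dimensional algebra $\mathcal A_\rho$ acts on the restriction of $\M_\infty$ to $\{\rho\}\times Z$. The multiplicity of a simple module in $\M_\infty[\rho,u]$ is the dimension of the fiber at $u$ of the direct summand cut out by a corresponding primitive idempotent. This is upper semicontinuous for the Zariski topology. So the inequality holds on all of $Y_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{upper} every irreducible subquotient of $\Pi(y)$ lies in the finite set $\PP(\rho)$. Shrink $K_0$ so that all members of this set have nonzero $K_0$-invariants. Since $\Pi(y)^{K_0}$ is finite-dimensional, $\Pi(y)$ has finite length. The point $y=(\rho,u)$ lies in the support of $\M_\infty$, so $u\in Y_p$. Proposition \ref{fam} now gives $[\Pi(y)]\geq[I(\phi)]$ whenever $\rho\preceq\phi$. In particular every member of $\PP(\rho)$ occurs. Part (1) is the case $\phi=\phi_\rho$, and part (2) follows from (L2) and Lemma \ref{size}.
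\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
Shrink $K_0$ so that $I_C\neq0$. By Proposition \ref{fam} and Lemma \ref{dense}, the space $C\times Y_p$ contains $y$, lies in the support of $\M_\infty$, and is equidimensional of dimension $h+\dim\WW$. The locus $\fa=0$ in it is defined by $h$ equations, so all its components have dimension at least $\dim\WW$. They lie in $Y(K^p,\bar r)$, which is equidimensional of dimension $\dim\WW$. So they are irreducible components of the eigenvariety, and one of them contains $y$.
\end{proof}

\subsection{Generic points}

\begin{proof}[Proof of Theorem \ref{ss}]
Let $\rho$ be the restriction of $r_x$, with parameter $\phi$ and prime ideal $\p\subset R_0$. We may assume $R_0/\p=\OO$, and it is enough to treat $\theta$-stable $K_0$. Let $f\in\HH\otimes E$ annihilate $\pi^{K_0}$ for every $\pi\in\Pi_\phi$. We must show that $f$ annihilates $\hat S(K^p,E)_\m[\p_x]$. This space is contained in $\Pi_\infty[\p]$, where $\Pi_\infty=\Hom_\OO^{\mathrm{cts}}(M_\infty,E)$.

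The space $X_0$ is smooth at $\rho$. By Lemmas \ref{size} and \ref{fibers}(3), the module $M_\infty(\lambda)[1/p]/\p$ is therefore locally free over the reduced Jacobson ring $R_p^\lambda[[x_1,\ldots,x_g]][1/p]$, and its nonzero dual fibers are isomorphic to $\bigoplus_{\pi\in\Pi_\phi}\pi^{K_0}$. So $f$ annihilates it, for every $\lambda$. In other words, $f$ annihilates the $K_p$-algebraic vectors of $\Pi_\infty[\p]$. It remains to show that these are dense.

By prime avoidance there is a system of parameters $\varpi,z_1,\ldots,z_m$ of $R_0$ such that the $z_i$ lie in $\p$ and generate $\p R_{0,\p}$. Let $\sigma$ be an irreducible $k$-representation of $K_p$. It occurs in the reduction of some $V_\lambda^\circ$. So $M_\infty\otimes_{\OO[[K_p]]}\sigma$ is a module over $R_\infty^\lambda/\varpi$ which is finite free over $S_\infty/\varpi$, and hence is zero or maximal Cohen--Macaulay. Thus $z_1,\ldots,z_m$ is a regular sequence on it. Since this holds for all $\sigma$, induction on $m$ shows that $M_\infty/(z_1,\ldots,z_m)$ is a projective compact $\OO[[K_p]]$-module.

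Its dual is then a direct summand of a completed sum of copies of the space of continuous functions on $K_p$. The algebraic vectors are dense in that space. Finally, $E=R_0[1/p]/\p$ is a direct factor of the finite $E$-algebra $R_0[1/p]/(z_1,\ldots,z_m)$, so $\Pi_\infty[\p]$ is a direct summand of this dual. Hence its algebraic vectors are dense as well.
\end{proof}

\end{document}
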